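\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{example}[theorem]{Example}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\FF}{\mathbb{F}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\vct}[1]{\mathbb{#1}}
\newcommand{\msf}[1]{\mathsf{#1}}
\newcommand{\mc}[1]{\mathcal{#1}}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\lev}{lev}

\title{Permanent versus Determinant under Permutation Symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Valiant conjectured that the $n\times n$ permanent is not the determinant of a polynomial-size matrix of affine forms. Exponential lower bounds are known under two kinds of symmetry assumption. Landsberg and Ressayre require the representation to respect diagonal scalings as well as permutations. Dawar and Wilsenach use permutations only, but require them to act by permuting the gates of a circuit. We settle the case left open by these results, in which the only symmetries are simultaneous permutations of rows and columns, and they may act on the representation by arbitrary changes of basis. Over every field of characteristic other than two, such a representation of the permanent has size $2^{\Omega(n)}$. The bound extends to powers of the permanent and to limits of representations, and it only needs a subgroup whose orbits on the indices have size at most four. We show that a small equivariant description has only weights of small support, like a low-degree dimension-free description in the sense of Levin and Chandrasekaran, and that it consequently has an extra symmetry which the permanent lacks. The same argument gives exponential lower bounds in two further settings: arithmetic circuits carrying a linear group action, and equivariant semidefinite programs that recognize graphs with a large stable set.
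\end{abstract}

\tableofcontents

\section{Introduction}\label{sec:intro}

Determinants describe polynomials in much the way that linear matrix inequalities describe convex sets. Every polynomial is the determinant of a \emph{pencil}, that is, a square matrix of affine forms, and a small pencil gives a fast way to evaluate it. A central conjecture of algebraic complexity theory, due to Valiant~\cite{Val}, states that the permanent
\[
\per_n(X)=\sum_{\sigma\in\msf S_n}\prod_{i=1}^nX_{i,\sigma(i)}
\]
has no pencil of size polynomial in $n$, unless the field has characteristic two. The permanent is unchanged when $X$ is conjugated by a permutation matrix. Natural pencils for polynomials with this symmetry often share it.

\begin{example}\label{ex:intro}
In each of the following pencils, conjugating $X$ by a permutation matrix amounts to a change of bases.
\begin{enumerate}[(a)]
\item The matrix $X$ itself is a pencil of size $n$ for the determinant.
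\item The Laplacian $\mathrm{diag}(X\mathbf 1)-X$ acts on the quotient of $n$-dimensional space by the all-ones vector $\mathbf 1$. By the matrix-tree theorem, this is a pencil of size $n-1$ for the generating polynomial of rooted spanning trees. The changes of basis come from the standard representation of $\msf S_n$, which is not a permutation representation.
\item Over $\CC$, Landsberg and Ressayre~\cite{LR} construct a pencil of size $\binom{2n}{n}-1$ for $\per_n$.
\end{enumerate}
\end{example}

The property common to these examples is the following.

\begin{definition}[Equivariant pencils~\cite{LR}]\label{def:pencil}
A \emph{pencil of size $s$} over a field $\FF$ is an affine map $A\colon\FF^{n\times n}\to\FF^{s\times s}$. It is \emph{equivariant} under a subgroup $\msf G\subseteq\msf S_n$ if for each $g\in\msf G$ there are invertible matrices $P_g,Q_g$ such that
\[
A(gXg^{-1})=P_g\,A(X)\,Q_g\qquad\text{for all }X.
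\]
\end{definition}

The matrices $P_g$ and $Q_g$ are otherwise arbitrary, and they need not depend multiplicatively on $g$. The problem we study is whether Valiant's conjecture holds for $\msf S_n$-equivariant pencils.

Two known theorems come close to this problem from different sides. Landsberg and Ressayre~\cite{LR} prove that Example~\ref{ex:intro}(c) is optimal among pencils respecting the full symmetry group of the permanent. That group contains a torus of row and column scalings, and their proof rests on the weights of this torus. Dawar and Wilsenach~\cite{DW} prove an exponential bound using permutations only. Their model is an arithmetic circuit whose gates are permuted by $\msf S_n$, and their proof rests on the stabilizers of individual gates. A pencil as in Definition~\ref{def:pencil} has neither a torus action nor a permuted basis. To our knowledge, no superpolynomial lower bound was known for it, even if one imposes equivariance under independent permutations of the rows and of the columns.

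Our approach has a parallel in the work of Levin and Chandrasekaran~\cite{LC}. They observed that descriptions of convex sets which make sense in every dimension consist of equivariant maps between representations \emph{generated in low degree}, and that this degree governs the behavior of the description. The related notion of \emph{level} that we use refers to no basis, so it suits Definition~\ref{def:pencil}. A small equivariant description in a single dimension is forced to have low level, and low level limits what it can describe.

\subsection{Our Framework and Contributions}

We prove lower bounds for three kinds of descriptions. All three use the same subgroup of $\msf S_n$. For $h\le n/4$, split the first $4h$ indices into $h$ blocks of four, and let $\msf H_h\cong(\msf A_4)^h$ consist of the permutations that act evenly within each block and fix all other indices.

\subsubsection{Determinantal Representations}

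Our main result answers the above problem affirmatively.

\begin{theorem}\label{thm:main}
Let $\FF$ be a field of characteristic other than two, let $h$ be even with $8\le h\le n/4$, and let $r\geq1$. If an $\msf H_h$-equivariant pencil of size $s$ has determinant $\per_n^r$, then
\[
s\ge 3^{h/70}.
\]
The same bound holds if $\per_n^r$ lies in the Zariski closure of the set of determinants of such pencils. In particular, for $n\ge32$ every $\msf S_n$-equivariant pencil for $\per_n$ has size at least $3^{(n-7)/280}$.
\end{theorem}

Together with Example~\ref{ex:intro}, this shows that the smallest $\msf S_n$-equivariant pencil over $\CC$ has size $2^{\Theta(n)}$ for the permanent and size $n$ for the determinant. Theorem~\ref{thm:main} is superpolynomial as soon as $h/\log n\to\infty$. It does not prove Valiant's conjecture, which over $\CC$ is equivalent to a superpolynomial bound for $h=O(\log n)$; see Remark~\ref{rmk:main}. We have not optimized the constants.

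\subsubsection{Arithmetic Circuits}

In a circuit with a linear group action, a symmetry may send an intermediate result to any linear combination of intermediate results. We therefore record only their spans.

\begin{definition}[Equivariant circuits]\label{def:circuit}
A \emph{$\msf G$-equivariant circuit} is a chain $\vct U_0\subseteq\vct U_1\subseteq\dots\subseteq\vct U_\ell$ of $\msf G$-stable subspaces of $\FF[X]$, where $\vct U_0$ consists of the polynomials of degree at most one and
\[
\vct U_{i+1}\subseteq\mathrm{span}\{ff':f,f'\in\vct U_i\}.
\]
It \emph{computes} every element of $\vct U_\ell$, and its \emph{size} is $\dim\vct U_\ell$.
\end{definition}

For the trivial group, this is polynomially equivalent to the usual notion of an arithmetic circuit. In characteristic zero it also includes the symmetric circuits of~\cite{DW} with polynomial overhead, because products of unbounded fan-in can be evaluated from power sums by Newton's identities.

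\begin{theorem}\label{thm:circuits}
With $\FF$ and $h$ as in Theorem~\ref{thm:main}, every $\msf H_h$-equivariant circuit computing a positive power of $\per_n$ has size at least $3^{h/35}$.
\end{theorem}

The permanents of all square submatrices of $X$ span an $\msf S_n$-equivariant circuit of size $\binom{2n}{n}$. So for the full symmetric group the answer is again $2^{\Theta(n)}$.

\subsubsection{Semidefinite Lifts}

Our last result concerns convex sets used as recognizers. A set $\mc C\subseteq\vct S^n$ of real symmetric matrices \emph{recognizes} a property of graphs on $n$ vertices if the graphs with that property are exactly those whose adjacency matrices lie in $\mc C$.

\begin{definition}[Equivariant lifts~\cite{FSP}]\label{def:lift}
A \emph{semidefinite lift of size $s$} is a description $\mc C=\pi(\vct S^s_+\cap\vct L)$, where $\vct L\subseteq\vct S^s$ is an affine subspace and $\pi$ is linear. It is \emph{$\msf G$-equivariant} if there is a homomorphism $\rho\colon\msf G\to\mathrm{GL}_s(\RR)$ such that the action $g\cdot Z=\rho(g)Z\rho(g)^\top$ preserves $\vct L$, and $\pi(g\cdot Z)=g\,\pi(Z)\,g^{-1}$ for all $Z\in\vct S^s_+\cap\vct L$.
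\end{definition}

\begin{theorem}\label{thm:sdp}
Let $n\ge32$ be divisible by $8$, and let $\mc C$ recognize the property of having a stable set of size $n/4$. Every $\msf H_{n/4}$-equivariant semidefinite lift of $\mc C$ has size at least $3^{n/280}$.
\end{theorem}

\subsection{Related Work}

Our results and proofs draw on the following areas.

\paragraph{Determinantal complexity:}
Without symmetry, only polynomial lower bounds are known for the permanent. Mignon and Ressayre~\cite{MR} proved the bound $n^2/2$, and recent preprints give cubic bounds~\cite{OAI,She}. Landsberg and Ressayre~\cite{LR} introduced equivariant pencils and proposed attacking Valiant's conjecture by showing that symmetry can be imposed at polynomial cost. Besides the bound $\binom{2n}{n}-1$, they prove the bound $2^n-1$ for pencils respecting scalings and permutations on one side. Both bounds are exact, whereas ours determines only the order of the exponent. Our proof follows their plan of finding a weight with a large orbit, with a finite $2$-group in place of the torus. The difficulty is that weights of a finite group can cancel, so a long product need not accumulate a large weight. We use an expander to prevent this. Pencils for powers of a polynomial also arise in the study of Ulrich complexity~\cite{BES}.

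\paragraph{Symmetric circuits and linear programs:}
Dawar and Wilsenach~\cite{DW} bound the size of circuits with permuted gates by means of support theorems, pebble games, and the graphs of Cai, F\"urer and Immerman~\cite{CFI}. Dawar, Pago and Seppelt~\cite{DPS} characterize the power of such circuits in terms of treewidth. Atserias, Dawar and Ochremiak~\cite{ADO} prove exponential bounds for linear programs that recognize graph properties and whose auxiliary variables are permuted by the group. Our obstruction is also a parity constraint on an expander, as in~\cite{CFI}. We detect it directly in the representations, which allows arbitrary linear actions. The step that locates a set of edges of intermediate size is familiar from proof complexity~\cite{BW}.

\paragraph{Extended formulations:}
Lower bounds for semidefinite lifts of particular polytopes are known both with equivariance~\cite{FSP} and without it~\cite{LRS}, and the arguments in~\cite{FSP} also exploit the fact that small invariant spaces have low degree. Theorem~\ref{thm:sdp} differs in that it applies to every convex set containing the prescribed adjacency matrices and no others. The sign function in its proof is the pseudo-expectation of Grigoriev~\cite{Gri} and Schoenebeck~\cite{Sch}, which we use as a linear operator on the lift.

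\paragraph{Representation stability:}
Consistent sequences and generation degree come from~\cite{CF,CEF}. Levin and Chandrasekaran~\cite{LC} apply them to conic descriptions, and in particular extend a description from one dimension to all others. They do not consider determinantal or circuit complexity. Kleshchev, Larsen and Tiep~\cite{KLT} measure representations of $\msf S_n$ by their restrictions to elementary abelian subgroups, and our Definition~\ref{def:level} is a variant of their notion of rank.

\subsection{Notation and Basics}\label{sec:notation}

\paragraph{Basics:}
Throughout, $\FF$ has characteristic other than two and $h$ is even with $8\le h\le n/4$. We write $[n]=\{1,\dots,n\}$ and $\msf H=\msf H_h$. Permutations act on matrices by $g\cdot X=gXg^{-1}$ and on polynomials by $(g\cdot f)(X)=f(g^{-1}\cdot X)$. The cone of positive semidefinite matrices in $\vct S^s$ is $\vct S^s_+$.

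\paragraph{Weights:}
Identify each block with the field $\FF_4=\{0,1,\alpha,\beta\}$. Then $\msf A_4$ is the group of maps $x\mapsto dx+b$ with $d\neq0$. Thus $\msf H$ contains the group $\msf E=\FF_4^h$ of blockwise translations and the group $(\FF_4^\times)^h$ of blockwise dilations. For $a,x\in\FF_4$ put $\chi_a(x)=(-1)^{\mathrm{tr}(ax)}$, where $\mathrm{tr}\colon\FF_4\to\FF_2$ is the trace. The characters of $\msf E$ are $\chi_c(g)=\prod_{v\in[h]}\chi_{c_v}(g_v)$ for $c\in\FF_4^h$. Since $2$ is invertible in $\FF$, every representation $\vct U$ of $\msf H$ is the direct sum of its \emph{weight spaces}
\[
\vct U^{(c)}=\{u\in\vct U:g\cdot u=\chi_c(g)u\text{ for all }g\in\msf E\}.
\]
The component of $u$ in $\vct U^{(c)}$ is
\begin{equation}\label{eq:component}
u^{(c)}=\frac1{|\msf E|}\sum_{g\in\msf E}\chi_c(g)\,g\cdot u .
\end{equation}
We call $c$ a \emph{weight of $\vct U$} if $\vct U^{(c)}\ne0$, and we write $|c|$ for the number of nonzero entries of $c$. Weights add under tensor products.

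\section{Background on Representation Stability}\label{sec:background}

We first recall the two notions that we take from~\cite{LC}. We then introduce a substitute for generation degree that can be bounded from the dimension of a single representation.

\subsection{Generation Degree}

A representation of $\msf S_n$ is \emph{generated in degree $k$} if it is spanned by vectors each of which is fixed by the pointwise stabilizer of some set of at most $k$ indices. This is the condition satisfied by the $n$th term of a sequence generated in degree $k$ in the sense of~\cite{CEF}. The basic example is $(\FF^n)^{\otimes k}$.

The entries of an equivariant map between tensor powers of $\FF^n$ depend only on the pattern of equalities among their indices. Using the same entries for all $n$ produces a sequence of equivariant maps, each of which is a submatrix of the next. Such a sequence is called \emph{freely-described} in~\cite{LC}, and a description built from freely-described maps is \emph{dimension-free}.

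\subsection{Level}

\begin{definition}[Level]\label{def:level}
The \emph{level} $\lev\vct U$ of a nonzero representation $\vct U$ of $\msf H$ is the maximum of $|c|$ over its weights $c$.
\end{definition}

Level obeys the same rules as generation degree. It is at most additive under tensor products, and the level of a direct sum is the largest level of a summand. Part (a) below compares the two notions, and part (b) is what makes level useful for lower bounds.

\begin{proposition}\label{prop:level}
Let $\vct U$ be a nonzero representation of $\msf H$.
\begin{enumerate}[(a)]
\item If $\vct U$ is the restriction of a representation of $\msf S_n$ generated in degree $k$, then $\lev\vct U\le k$.
\item We have $\dim\vct U\ge3^{\lev\vct U}$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Each spanning vector is fixed by the translations of all but at most $k$ blocks. The same is then true of its components~\eqref{eq:component}, so their weights are supported on these blocks.

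(b) A dilation $d\in(\FF_4^\times)^h$ maps $\vct U^{(c)}$ isomorphically onto $\vct U^{(c/d)}$, where division is entrywise. So if $c$ is a weight, then so are all $3^{|c|}$ vectors with the same support.
\end{proof}

\section{Structural Results on Small Equivariant Descriptions}\label{sec:structure}

We first show that in characteristic zero, equivariant circuits of polynomial size are dimension-free in the literal sense. This makes the parallel with~\cite{LC} precise. The remaining subsections use level instead of generation degree, which lets us reach exponential size and positive characteristic.

\subsection{Extending a Small Circuit to a Dimension-Free One}

\begin{proposition}\label{prop:free}
Let $\FF$ have characteristic zero, fix $k\ge2$, and let $n$ be sufficiently large in terms of $k$. Suppose an $\msf S_n$-invariant polynomial $f$ is computed by an $\msf S_n$-equivariant circuit of size $s\le n^k$. Then $f$ is the output of a recursion
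\[
T_0=B_0(1,X),\qquad T_{i}=B_i(T_{i-1}\otimes T_{i-1})\quad(1\le i\le\ell),\qquad f=B_{\ell+1}(T_\ell),
\]
where $\ell\le s$, each $T_i$ lies in $\vct W=((\FF^n)^{\otimes k})^{\oplus s}$, and each linear map $B_i$ is the $n$th term of a freely-described sequence.
\end{proposition}

\begin{proof}
Call $n-\lambda_1$ the depth of the irreducible representation indexed by a partition $\lambda$. The constituents of $(\FF^n)^{\otimes k}$ are exactly the irreducibles of depth at most $k$. An irreducible of depth $j\le n/2$ has dimension at least $\binom{n-j}{j}$. Indeed, we can build a standard tableau by starting the first row with $1,\dots,j$ and placing any $j$ of the other numbers in the lower rows. For $k<j\le2k$ and large $n$, this dimension exceeds $n^k$.

Delete repetitions from the chain $\vct U_0\subseteq\dots\subseteq\vct U_\ell$, so that $\ell\le s$. The constituents of $\vct U_0$ have depth at most two. If those of $\vct U_{i-1}$ have depth at most $k$, then those of $\vct U_i$ have depth at most $2k$, because $\vct U_i$ is a subquotient of $\vct U_{i-1}\otimes\vct U_{i-1}$. The dimension bound then forces depth at most $k$.

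Hence there are equivariant surjections $p_i\colon\vct W^*\to\vct U_i$, and we view $p_i$ as a polynomial map $X\mapsto T_i\in\vct W$. The image of the product map $\vct W^*\otimes\vct W^*\to\FF[X]$ induced by $p_{i-1}$ contains $\vct U_i$. By complete reducibility, $p_i$ factors equivariantly through this map, and the transpose of the factor is $B_i$. The map $B_0$ is given by $p_0$, and $B_{\ell+1}$ is an invariant preimage of $f$ under $p_\ell$. All of these are equivariant maps between sums of tensor powers, so they extend to freely-described sequences.
\end{proof}

The group permutes the entries of the $T_i$. So in characteristic zero, equivariant circuits of polynomial size compute the same invariant polynomials as the symmetric circuits of polynomial size in~\cite{DW}.

\subsection{Weights That Small Representations Avoid}\label{sec:expander}

We use the following theorem of Marcus, Spielman and Srivastava~\cite{MSS}: for every even $h$, there is a union of three perfect matchings between two sets of size $h/2$ whose adjacency matrix has second largest eigenvalue at most $2\sqrt2$. Parallel edges are allowed.

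Fix such a multigraph on the set of blocks $[h]=L\sqcup R$. Its edge set $\mc E$ has size $m=3h/2$. Label the three matchings by $1,\alpha,\beta$. For an edge $e=uv$ with label $a$, let $w_e\in\FF_4^h$ have the entry $a$ in positions $u$ and $v$ and zeros elsewhere. For $S\subseteq\mc E$ put
\[
w(S)=\sum_{e\in S}w_e .
\]
The map $w$ turns symmetric differences into sums. We call $S$ \emph{light} if $|S|<h/2$, and \emph{balanced} if $h/2\le|S|\le h$. A set that is neither light nor balanced has a light complement.

\begin{lemma}\label{lem:expander}
Let $S\subseteq\mc E$.
\begin{enumerate}[(a)]
\item We have $w(S)=0$ if and only if $S=\emptyset$ or $S=\mc E$.
\item If $S$ is balanced, then $w(S)$ is not a weight of any representation of $\msf H$ of dimension less than $3^{h/35}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $d_v$ be the number of edges of $S$ at $v$. The three labels sum to zero and no nonempty proper subset of them does. So the $v$th entry of $w(S)$ is nonzero exactly when $d_v\in\{1,2\}$, which gives
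\[
2|w(S)|=\sum_vd_v(3-d_v)=6|S|-\sum_vd_v^2 .
\]
Let $D$ be the real $h\times m$ incidence matrix, so that $DD^\top$ is the adjacency matrix plus $3I$. Then $D^\top D$ has the eigenvalue $6$ on the all-ones vector, and its other eigenvalues are at most $3+2\sqrt2$. Therefore
\[
\sum_vd_v^2=\|D\mathbf 1_S\|^2\le6\,\frac{|S|^2}{m}+(3+2\sqrt2)\Big(|S|-\frac{|S|^2}{m}\Big),
\]
and so
\[
|w(S)|\ge\frac{3-2\sqrt2}{2}\cdot\frac{|S|(m-|S|)}{m}.
\]
This proves (a). For balanced $S$ the last fraction is at least $h/3$, so $|w(S)|\ge(3-2\sqrt2)h/6>h/35$. Part (b) now follows from Proposition~\ref{prop:level}(b).
\end{proof}

We test polynomials on affine subspaces adapted to these weights.

\begin{definition}[Test families and even polynomials]\label{def:even}
A \emph{test family} is a finite list $(Y_j)_{j\in J}$ of $n\times n$ matrices with $\mc E\subseteq J$, such that $Y_e$ has weight $w_e$ for $e\in\mc E$ and all other $Y_j$ have weight zero. Given a test family and $f\in\FF[X]$, put
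\[
\tilde f(y)=f\Big(I+\sum_{j\in J}y_jY_j\Big).
\]
The \emph{odd set} of a monomial in $y$ is the set of $e\in\mc E$ for which $y_e$ has an odd exponent. We call $f$ \emph{even} if all monomials of $\tilde f$ have empty odd set.
\end{definition}

A translation $g\in\msf E$ multiplies $y_e$ by $\chi_{w_e}(g)$. Since $w(\mc E)=0$, it changes the signs of an even number of edge variables. Changing the sign of a single edge variable is therefore not induced by any translation. We show next that small equivariant descriptions respect this sign change anyway. In Sections~\ref{sec:pencils} and~\ref{sec:circ}, the test family is arbitrary and fixed.

\subsection{Small Pencils}\label{sec:pencils}

We use Amitsur's formula~\cite{Ami,RS}. Let $(N_j)_{j\in J}$ be square matrices of equal size. For a word $\omega=j_1\cdots j_k$, write $N_\omega=N_{j_1}\cdots N_{j_k}$ and $y^\omega=y_{j_1}\cdots y_{j_k}$. Then, as formal power series over any field,
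\begin{equation}\label{eq:amitsur}
\det\Big(I-\sum_{j\in J}y_jN_j\Big)=\prod_{\omega}\det\big(I-y^\omega N_\omega\big),
\end{equation}
where $\omega$ ranges over the Lyndon words for a fixed order on $J$. To see this, recall that every word is uniquely a nonincreasing product of Lyndon words. Hence $(I-\sum_jy_jN_j)^{-1}$ is the product of the series $(I-y^\omega N_\omega)^{-1}$ in decreasing order, and we take determinants.

\begin{theorem}\label{thm:even-pencil}
Let $A$ be an $\msf H$-equivariant pencil of size $s<3^{h/70}$ such that $A(I)$ is invertible. Then $f=\det A$ is even.
\end{theorem}

\begin{proof}
Put $N(X)=I-A(I)^{-1}A(I+X)$. This map is linear in $X$, and $f(I+X)=f(I)\det(I-N(X))$. Each $g\in\msf H$ fixes $I$, so $A(I)=P_gA(I)Q_g$. Consequently
\begin{equation}\label{eq:conj}
N(g\cdot X)=Q_g^{-1}N(X)Q_g .
\end{equation}
For $k\ge1$, consider the linear map
\[
\mu_k\colon(\FF^{n\times n})^{\otimes k}\to\FF^{s\times s},\qquad X_1\otimes\dots\otimes X_k\mapsto N(X_1)\cdots N(X_k).
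\]
Its kernel is $\msf H$-stable by~\eqref{eq:conj}. The quotient by this kernel is thus a representation of $\msf H$, whether or not $g\mapsto Q_g$ is multiplicative. It has dimension at most $s^2<3^{h/35}$.

Put $N_j=N(Y_j)$, and let $S(\omega)$ be the odd set of $y^\omega$. For $\omega=j_1\cdots j_k$, the tensor $Y_{j_1}\otimes\dots\otimes Y_{j_k}$ has weight $w(S(\omega))$. By Lemma~\ref{lem:expander}(b), its image in the above quotient vanishes if $S(\omega)$ is balanced. In other words,
\begin{equation}\label{eq:vanish}
N_\omega=0\qquad\text{whenever $S(\omega)$ is balanced.}
\end{equation}

By~\eqref{eq:amitsur}, it suffices to show for every word $\omega$ that all monomials of $\det(I-y^\omega N_\omega)$ have empty odd set. There are three cases.
\begin{enumerate}[(i)]
\item If $S(\omega)=\emptyset$, then every power of $y^\omega$ has empty odd set.
\item If $\emptyset\ne S(\omega)\ne\mc E$, then $c=w(S(\omega))$ is nonzero by Lemma~\ref{lem:expander}(a). Choose $g\in\msf E$ with $\chi_c(g)=-1$. Then~\eqref{eq:conj} gives $Q_g^{-1}N_\omega Q_g=-N_\omega$, so $\det(I-tN_\omega)=\det(I+tN_\omega)$. As the characteristic is not two, only even powers of $t=y^\omega$ occur.
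\item Suppose $S(\omega)=\mc E$. Appending a letter to a word changes the size of its odd set by at most one. So some prefix of $\omega$ has an odd set of size exactly $h/2$. By~\eqref{eq:vanish}, the product along this prefix vanishes. Hence $N_\omega=0$ and the determinant equals $1$.\qedhere
\end{enumerate}
\end{proof}

\subsection{Small Circuits}\label{sec:circ}

\begin{theorem}\label{thm:even-circuit}
Every $\msf H$-invariant polynomial computed by an $\msf H$-equivariant circuit of size less than $3^{h/35}$ is even.
\end{theorem}

\begin{proof}
Suppose $f$ has weight $c$, and let $g\in\msf E$. Replacing each $y_e$ by $\chi_{w_e}(g)y_e$ multiplies $\tilde f$ by $\chi_c(g)$. Comparing coefficients gives
\begin{equation}\label{eq:monomial}
w(S)=c\qquad\text{for the odd set $S$ of every monomial of }\tilde f.
\end{equation}

Let $\vct V$ be the vector space of polynomials $f$ for which all monomials of $\tilde f$ have light odd sets. We prove $\vct U_i\subseteq\vct V$ by induction. This holds for $i=0$ because $1<h/2$. Assume it for $i$, and let $f\in\vct U_{i+1}$ be a nonzero vector of some weight $c$. The odd set of a product of two monomials is the symmetric difference of their odd sets. So every odd set $S$ occurring in $\tilde f$ has size less than $h$. By~\eqref{eq:monomial}, $w(S)$ is a weight of $\vct U_{i+1}$, so $S$ is not balanced by Lemma~\ref{lem:expander}(b). Hence $S$ is light and $f\in\vct V$. Weight vectors span $\vct U_{i+1}$, which completes the induction.

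If $f\in\vct U_\ell$ is invariant, then its odd sets are light and satisfy $w(S)=0$. They are empty by Lemma~\ref{lem:expander}(a).
\end{proof}

\subsection{Small Semidefinite Lifts}

Here $\FF=\RR$. Fix an edge $e_0\in\mc E$. Two light sets differ in fewer than $m$ edges, so $w$ is injective on light sets by Lemma~\ref{lem:expander}(a). We may therefore define
\[
\theta(c)=\begin{cases}(-1)^{|S\cap\{e_0\}|}&\text{if $c=w(S)$ for a light set $S$,}\\0&\text{otherwise.}\end{cases}
\]
On any representation of $\msf H$, let $\tau$ be the linear operator $\tau u=\sum_c\theta(c)u^{(c)}$.

\begin{theorem}\label{thm:tau}
If $\mc C\subseteq\vct S^n$ has an $\msf H$-equivariant semidefinite lift of size $s<3^{h/70}$, then $\tau\mc C\subseteq\mc C$.
\end{theorem}

\begin{proof}
Let $Z\in\vct S^s_+\cap\vct L$. By~\eqref{eq:component}, the operator $\tau$ is a linear combination of elements of $\msf E$ whose coefficients sum to $\theta(0)=1$. Hence $\tau Z\in\vct L$ and $\pi(\tau Z)=\tau\pi(Z)$. It remains to show that $\tau Z\succeq0$.

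Choose a basis of $\RR^s$ consisting of weight vectors for $\rho$, with weights $c_1,\dots,c_s$. This change of basis acts on $\vct S^s$ by a congruence, so it preserves $\vct S^s_+$. In the new basis, the $(i,j)$ entry of $Z$ has weight $c_i+c_j$. Thus $\tau Z$ is the entrywise product of $Z$ with the matrix $\Theta_{ij}=\theta(c_i+c_j)$. By the Schur product theorem, it suffices to show that $\Theta\succeq0$.

Write $i\sim j$ if $c_i+c_j$ lies in the image of $w$. This is an equivalence relation, and $\Theta_{ij}=0$ unless $i\sim j$. Suppose $c_i+c_j=w(S)$. This is a weight of $\vct S^s$, whose dimension is at most $s^2<3^{h/35}$, so $S$ is not balanced. Since $S$ and its complement have the same image under $w$, we get $c_i+c_j=w(S_{ij})$ for a light set $S_{ij}$.

If $i\sim j\sim k$, then the symmetric difference of $S_{ij}$, $S_{ik}$ and $S_{jk}$ lies in the kernel of $w$ and has fewer than $3h/2=m$ elements. It is therefore empty, which gives $\Theta_{ij}=\Theta_{ik}\Theta_{jk}$. Fixing one index $k$ in each equivalence class, we see that $\Theta$ is block diagonal with blocks of the form $\xi\xi^\top$.
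\end{proof}

\section{Lower Bounds}\label{sec:bounds}

We now show that the permanent and the stable set problem both violate the symmetry found in Section~\ref{sec:structure}.

\subsection{The Permanent}

\begin{proposition}\label{prop:per}
There is a test family for which no positive power of $\per_n$ is even.
\end{proposition}

\begin{proof}
For $v\in[h]$ and $a\in\FF_4$, let $z_{v,a}\in\FF^n$ equal $\chi_a$ on block $v$ and zero elsewhere. Its weight has the entry $a$ in position $v$ and zeros elsewhere. Below we write each edge as $e=uv$ with $u\in L$ and $v\in R$. The test family consists of the following rank-one matrices:
\begin{enumerate}[(i)]
\item $Y_e=z_{u,a}z_{v,a}^\top$ for each edge $e=uv$ with label $a\in\{\alpha,\beta\}$;
\item $Y_e=z_{v,1}z_{u,1}^\top$ for each edge $e=uv$ with label $1$;
\item $z_{v,0}z_{u,0}^\top$ for each edge $uv$ with label $1$;
\item $z_{v,0}z_{v,0}^\top$ and $z_{v,1}z_{v,1}^\top$ for each $v\in[h]$.
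\end{enumerate}
The matrices in (i) and (ii) have weight $w_e$, and those in (iii) and (iv) have weight zero. There are $h+h/2+h/2+2h=4h$ matrices in total.

All of them are supported on the first $4h$ rows and columns. The remaining identity block of $I+\sum_jy_jY_j$ does not affect the permanent, so we may assume $n=4h$. Write $Y_j=p_jq_j^\top$ as above. The monomial $\prod_{j\in J}y_j$ has degree $n$, so the summand $I$ does not contribute to its coefficient in $\per_n(I+\sum_jy_jY_j)$. Summing over bijections $\phi\colon[n]\to J$, this coefficient is
\[
\sum_{\phi}\sum_{\sigma\in\msf S_n}\prod_{i=1}^np_{\phi(i)}(i)\,q_{\phi(i)}(\sigma(i))=\per\,[p_j]_{j\in J}\cdot\per\,[q_j]_{j\in J},
\]
where the two matrices have the $p_j$ and the $q_j$ as their columns.

After reordering columns, both matrices are block diagonal with $4\times4$ blocks. The vectors $p_j$ supported on a block in $L$ are $\chi_0,\chi_1,\chi_\alpha,\chi_\beta$, and those supported on a block in $R$ are $\chi_0,\chi_0,\chi_1,\chi_1$. For the $q_j$, the roles of $L$ and $R$ are exchanged. Up to the order of rows and columns, the two kinds of blocks and their permanents are
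\[
\per\begin{bmatrix}1&1&1&1\\1&1&-1&-1\\1&-1&1&-1\\1&-1&-1&1\end{bmatrix}=8,
\qquad
\per\begin{bmatrix}1&1&1&1\\1&1&1&1\\1&1&-1&-1\\1&1&-1&-1\end{bmatrix}=-8 .
\]
Each kind occurs $h$ times in total. The coefficient is therefore $(-64)^h$, which is nonzero in $\FF$.

Let $F(y)=\per_n(I+\sum_jy_jY_j)$, and obtain $F'$ from $F$ by changing the sign of one edge variable. We have just shown that $F'\ne F$. If $\per_n^r$ were even, then $(F'/F)^r=1$ in the field $\FF(y)$, so $F'/F$ would be constant. Since $F(0)=F'(0)=1$, this would give $F'=F$, a contradiction.
\end{proof}

For the determinant the corresponding coefficient vanishes, as Example~\ref{ex:intro}(a) requires, because the second kind of block has repeated columns.

\begin{proof}[\textbf{Proof (Theorem~\ref{thm:main})}]
Use the test family of Proposition~\ref{prop:per}, and choose a monomial of $\widetilde{\per_n^r}$ with nonempty odd set. Let $\Lambda(f)$ be the coefficient of this monomial in $\tilde f$, which is a linear function of $f$. If $s<3^{h/70}$, then Theorem~\ref{thm:even-pencil} shows that the determinant $f$ of every $\msf H$-equivariant pencil of size $s$ satisfies
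\[
f(I)\,\Lambda(f)=0 .
\]
This is a polynomial equation in the coefficients of $f$, so it also holds on the Zariski closure. It fails for $f=\per_n^r$. The last claim follows by taking $h=2\lfloor n/8\rfloor\ge(n-7)/4$.
\end{proof}

\begin{proof}[\textbf{Proof (Theorem~\ref{thm:circuits})}]
Combine Theorem~\ref{thm:even-circuit} with Proposition~\ref{prop:per}.
\end{proof}

\begin{remark}\label{rmk:main}
We comment on two aspects of the hypothesis in Theorem~\ref{thm:main}.
\begin{itemize}
\item The definition in~\cite{LR} also allows $A(g\cdot X)=P_gA(X)^\top Q_g$. This makes no difference here. Such a $g$ has a square that acts without transposition, and $\msf H$ is generated by $3$-cycles, which are squares.
\item The group cannot be shrunk to $h=O(\log n)$ without proving Valiant's conjecture. Over $\CC$, any pencil of size $s$ for $\per_n$ yields a layered algebraic branching program of size $s^{O(1)}$~\cite{MV}. Join its $12^h$ translates under $\msf H$ in parallel and divide the labels leaving the source by $12^h$. The group permutes these copies, so the standard conversion back to a determinant~\cite{Val} gives an $\msf H$-equivariant pencil of size $12^hs^{O(1)}$.
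\end{itemize}
\end{remark}

\subsection{Stable Sets}

\begin{proof}[\textbf{Proof (Theorem~\ref{thm:sdp})}]
Let $h=n/4$. For $\varepsilon\in\{\pm1\}^{\mc E}$, define a graph $G(\varepsilon)$ on $[n]$ as follows. Each block is a clique. A vertex $x$ of block $u$ is adjacent to a vertex $x'$ of another block $v$ if some edge $e=uv$, with label $a$, satisfies $\chi_a(x)\chi_a(x')\ne\varepsilon_e$.

A stable set of size $h$ is thus a choice of one element $x_v$ from each block such that
\[
\chi_a(x_u)\chi_a(x_v)=\varepsilon_e\qquad\text{for every edge $e=uv$ with label $a$.}
\]
For $\varepsilon=\mathbf 1$, the choice $x_v=0$ works. In general, multiplying all these equations gives $\prod_e\varepsilon_e=1$, because $\chi_1\chi_\alpha\chi_\beta=1$. So if $\varepsilon^*$ has its only negative entry at $e_0$, then $G(\varepsilon^*)$ has no stable set of size $h$.

Each entry of the adjacency matrix $X(\varepsilon)$ depends on at most three of the signs. We can therefore expand it uniquely as
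\[
X(\varepsilon)=\sum_{|S|\le3}X_S\prod_{e\in S}\varepsilon_e .
\]
A translation $g\in\msf E$ maps $G(\varepsilon)$ to the graph with signs $\chi_{w_e}(g)\varepsilon_e$. Comparing coefficients shows that $X_S$ has weight $w(S)$. All sets in the sum are light, since $3<h/2$. Hence
\[
\tau X(\mathbf 1)=\sum_{|S|\le3}(-1)^{|S\cap\{e_0\}|}X_S=X(\varepsilon^*).
\]
The set $\mc C$ contains $X(\mathbf 1)$ but not $X(\varepsilon^*)$. By Theorem~\ref{thm:tau}, every $\msf H$-equivariant lift of $\mc C$ has size at least $3^{h/70}=3^{n/280}$.
\end{proof}

\section{Conclusions and Future Work}

We proved that permutation symmetry alone forces determinantal representations of the permanent to have exponential size, however the permutations act on the representation. The argument shows that the representations in a small equivariant description have low level, so they miss the weights needed to detect a global parity on an expander. The same reasoning covered arithmetic circuits and semidefinite lifts. Several questions remain.

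\begin{enumerate}[align=left, font=\textbf]
\item[(Optimal exponent)] The smallest $\msf S_n$-equivariant pencil for $\per_n$ over $\CC$ has size between $3^{(n-7)/280}$ and $4^n$. What is the correct base of the exponential?

\item[(One-sided symmetry)] Is there a superpolynomial bound for pencils that respect only permutations of the rows? Level alone cannot give one, since the permanent is a polynomial in the row-symmetric sums $\sum_i\prod_{j\in B}X_{ij}$ with $B\subseteq[n]$, and each of these can be computed at level one.

\item[(Symmetrization)] Can every pencil for an $\msf S_n$-invariant polynomial over $\CC$ be replaced by an $\msf H_h$-equivariant one with $h/\log n\to\infty$, at polynomial cost? By Theorem~\ref{thm:main}, this would imply Valiant's conjecture over $\CC$.

\item[(Other cones)] Does Theorem~\ref{thm:sdp} extend to equivariant lifts over quantum relative entropy cones?
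\end{enumerate}

\begin{thebibliography}{99}\small

\bibitem{Ami} S. A. Amitsur. On the characteristic polynomial of a sum of matrices. \emph{Linear and Multilinear Algebra}, 8, 1980.

\bibitem{ADO} A. Atserias, A. Dawar, and J. Ochremiak. On the power of symmetric linear programs. \emph{Journal of the ACM}, 68, 2021.

\bibitem{BW} E. Ben-Sasson and A. Wigderson. Short proofs are narrow---resolution made simple. \emph{Journal of the ACM}, 48, 2001.

\bibitem{BES} M. Bl\"aser, D. Eisenbud, and F.-O. Schreyer. Ulrich complexity. \emph{Differential Geometry and its Applications}, 55, 2017.

\bibitem{CFI} J.-Y. Cai, M. F\"urer, and N. Immerman. An optimal lower bound on the number of variables for graph identification. \emph{Combinatorica}, 12, 1992.

\bibitem{CEF} T. Church, J. S. Ellenberg, and B. Farb. FI-modules and stability for representations of symmetric groups. \emph{Duke Mathematical Journal}, 164, 2015.

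\bibitem{CF} T. Church and B. Farb. Representation theory and homological stability. \emph{Advances in Mathematics}, 245, 2013.

\bibitem{DPS} A. Dawar, B. Pago, and T. Seppelt. Symmetric algebraic circuits and homomorphism polynomials. Preprint, 2025.

\bibitem{DW} A. Dawar and G. Wilsenach. Symmetric arithmetic circuits. In \emph{Proceedings of ICALP}, 2020. Full version: arXiv:2002.06451.

\bibitem{FSP} H. Fawzi, J. Saunderson, and P. A. Parrilo. Equivariant semidefinite lifts and sum-of-squares hierarchies. \emph{SIAM Journal on Optimization}, 25, 2015.

\bibitem{Gri} D. Grigoriev. Linear lower bound on degrees of Positivstellensatz calculus proofs for the parity. \emph{Theoretical Computer Science}, 259, 2001.

\bibitem{KLT} A. Kleshchev, M. Larsen, and P. H. Tiep. Level, rank, and tensor growth of representations of symmetric groups. Preprint, 2022.

\bibitem{LR} J. M. Landsberg and N. Ressayre. Permanent v.\ determinant: an exponential lower bound assuming symmetry and a potential path towards Valiant's conjecture. \emph{Differential Geometry and its Applications}, 55, 2017.

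\bibitem{LRS} J. R. Lee, P. Raghavendra, and D. Steurer. Lower bounds on the size of semidefinite programming relaxations. In \emph{Proceedings of STOC}, 2015.

\bibitem{LC} E. Levin and V. Chandrasekaran. Dimension-free descriptions of convex sets. arXiv:2307.04230, 2023.

\bibitem{MV} M. Mahajan and V. Vinay. Determinant: combinatorics, algorithms, and complexity. \emph{Chicago Journal of Theoretical Computer Science}, 1997.

\bibitem{MSS} A. W. Marcus, D. A. Spielman, and N. Srivastava. Interlacing families IV: bipartite Ramanujan graphs of all sizes. \emph{SIAM Journal on Computing}, 47, 2018.

\bibitem{MR} T. Mignon and N. Ressayre. A quadratic bound for the determinant and permanent problem. \emph{International Mathematics Research Notices}, 2004.

\bibitem{OAI} OpenAI. A cubic lower bound for border determinantal complexity of the permanent. Preprint, \texttt{github.com/openai/math}, 2026.

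\bibitem{RS} C. Reutenauer and M.-P. Sch\"utzenberger. A formula for the determinant of a sum of matrices. \emph{Letters in Mathematical Physics}, 13, 1987.

\bibitem{Sch} G. Schoenebeck. Linear level Lasserre lower bounds for certain $k$-CSPs. In \emph{Proceedings of FOCS}, 2008.

\bibitem{She} K. Sheshadri. Cubic lower bounds for the permanent in odd characteristic, for Pfaffian representations, and for polynomial entries. arXiv:2610.40484, 2026.

\bibitem{Val} L. G. Valiant. Completeness classes in algebra. In \emph{Proceedings of STOC}, 1979.

\end{thebibliography}

\end{document}
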